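\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\Q{{\bf Q}}
\def\FF{{\cal F}}
\def\UU{{\cal U}}
\def\HH{{\cal H}}
\def\eps{\varepsilon}
\def\wh{\widehat}
\def\dist{{\rm dist}}
\def\dv{{\rm div}\,}
\def\pf{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$ \bigskip}}

\begin{document}

\title{\Large\bf Lipschitz harmonic capacity and the least drift
needed for Brownian motion to avoid a set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brownian motion with a measure-valued drift in the Kato class hits the
same sets as Brownian motion. We determine how much drift is needed to
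change this. For a compact set $F\subset\R^d$, $d\ge3$, the least
expected total variation of an adapted drift that keeps Brownian motion
off $F$ is the Newtonian potential of a measure on $F$ whose mass is
exactly the Lipschitz harmonic capacity of $F$. We give sharp two-sided
estimates for this cost at every starting point.

In every dimension $d\ge2$, a drift of arbitrarily small total variation
can keep Brownian motion off $F$ forever if and only if $F$ is removable
for Lipschitz harmonic functions. In the plane this means zero analytic
capacity, and for sets of finite $(d-1)$-dimensional measure it means
pure unrectifiability. In these two cases the drift can be taken
absolutely continuous. We also show that an arbitrarily small absolutely
continuous drift can remove all double points of three-dimensional
Brownian motion.
\end{abstract}

\bigskip
\noindent{\bf AMS 2020 Mathematics Subject Classification}:
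Primary: 60J45, 31B15; Secondary: 60J65, 93E20, 30C85, 28A75.

\bigskip
\noindent{\bf Keywords and phrases:} Brownian motion, non-symmetric
diffusion, singular drift, hitting probability, singular control,
Lipschitz harmonic capacity, analytic capacity, removable set,
rectifiability, double points

\section{Introduction}

This paper grows out of the work of Bass and Chen \cite{BC} and of Kim
and Song \cite{KS1,KS2} on diffusions with measure-valued drifts.
Brownian motion with a drift in the Kato class ${\bf K}_{d,1}$ has the
form
\begin{equation}\label{e:X}
X_t=x+W_t+A_t,
\end{equation}
where $W$ is a Brownian motion and $A$ is a process of finite variation.
Kim and Song proved two-sided estimates of the classical form for its
density and, in Lipschitz domains, for its Green function. One
consequence is that $X$ hits the same sets as $W$, namely those of
positive Newtonian capacity. We ask what survives when nothing about $A$
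is controlled except its total variation, and how large the total
variation must be for $X$ to miss a given set.

We work in $\R^d$, $d\ge2$, and $F$ denotes a nonempty compact set. The
process $W$ is a standard Brownian motion started at $0$, relative to a
filtration $(\FF_t)$ satisfying the usual conditions.

\begin{defn}
A drift is an adapted right continuous process $A$ of locally finite
variation, with $A_{0-}=0$. Its total variation on $[0,t]$ is denoted
by $|A|_t$. For $X$ as in (\ref{e:X}), let
$$
T_F:=\inf\{t\ge0:\ X_t\in F\ \mbox{ or }\ X_{t-}\in F\}.
$$
We say that $X$ avoids $F$ if $T_F=\infty$ almost surely. The cost of
avoiding $F$ from $x\notin F$ is
$$
V_F(x):=\inf\big\{\E|A|_\infty:\ x+W+A\mbox{ avoids }F\big\}.
$$
\end{defn}

As is usual in singular control, a drift may jump, and a jump costs its
length. The answer to our question involves a notion from harmonic
approximation; see \cite{P,MP}.

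\begin{defn}\label{d:rem}
The set $F$ is removable if every Lipschitz function on an open set
$U\supset F$ that is harmonic in $U\setminus F$ is harmonic in $U$. The
Lipschitz harmonic capacity of $F$ is
$$
\kappa(F):=\sup|\langle\Delta u,1\rangle|,
$$
where $u$ runs over the $1$-Lipschitz functions on $\R^d$ that are
harmonic in $F^c$ and satisfy $\nabla u\to0$ at infinity. We put
$\kappa(\emptyset):=0$.
\end{defn}

Since Kakutani \cite{K}, the sets that Brownian motion misses have been
known to be the removable sets for bounded harmonic functions. Drifts of
finite energy cannot make the process miss any other set, by Girsanov's
theorem. Peres and Sousi \cite{PS} proved that hitting probabilities and
double points are also stable under deterministic $1/2$-H\"older drifts.
Removability in the sense of Definition \ref{d:rem} is much more delicate.
Its critical dimension is $d-1$ rather than $d-2$, and it is not decided
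by size. In the plane it is equivalent to zero analytic capacity, the
subject of Painlev\'e's problem, by Tolsa's theorem \cite{T1}. For sets
with $\HH^{d-1}(F)<\infty$ it is equivalent to pure unrectifiability
\cite{D,DM,NTV}. See \cite{T2} for a survey, including the geometric
description of $\kappa$ due to D\c{a}browski and Tolsa. We have not
found in the literature an interpretation of $\kappa$ in terms of
Brownian paths.

In this paper we show that $\kappa$ is the price of avoidance. Let
$d\ge3$, and let $\Gamma$ be the Newtonian kernel,
$-\Delta\Gamma=\delta_0$. We prove in Theorem \ref{t:cap} that
$V_F=\Gamma*\lambda_F$ for a positive measure $\lambda_F$ on $F$, and that
\begin{equation}\label{e:main1}
\lim_{|x|\to\infty}\frac{V_F(x)}{\Gamma(x)}=\lambda_F(F)=\kappa(F).
\end{equation}
In Theorem \ref{t:two} we establish the two-sided estimate
\begin{equation}\label{e:main2}
V_F(x)\asymp\int_0^\infty
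\frac{\kappa(F\cap\overline B(x,r))}{r^{d-1}}\,dr,\qquad x\notin F,
\end{equation}
with constants depending only on $d$. The right side is Wiener's
integral, with $\kappa$ in place of Newtonian capacity. Any drift that
spends less than $V_F(x)$ obeys a quantitative lower bound on the
probability of hitting $F$ (Corollary \ref{c:hit}).

For all $d\ge2$, we then prove that $F$ can be avoided forever with
arbitrarily small total variation if and only if $F$ is removable
(Theorem \ref{t:rem}). If $F$ is removable and either $d=2$ or
$\HH^{d-1}(F)<\infty$, jumps are unnecessary. One can use a smooth drift
vector field with small expected cost, discounted in time when $d=2$
(Theorem \ref{t:smooth} and Lemma \ref{l:neg}). One can also use an
absolutely continuous drift whose total variation is small on every path
(Corollary \ref{c:geo}). For example, planar Brownian motion visits the
four-corner Cantor set, which has positive length, at arbitrarily large
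times. Yet a total push of size $\eps$ keeps it off that set for all time.
No such statement holds for a set of positive length on a rectifiable
curve. Our last result, Theorem \ref{t:simple}, makes three-dimensional
Brownian motion self-avoiding with an arbitrarily small push. For
general removable sets in dimension $d\ge3$ our drifts use jumps; we do
not settle here whether these can always be dispensed with.

Several ingredients are classical. Describing the value of a singular
control problem with a state constraint as a maximal subsolution is a
standard idea; see \cite{AB,BR} for such problems. Lemma \ref{l:loc} is
Vitushkin's localization. Section 5 uses occupation measures to pass to
Markov controls, in the spirit of \cite{KSt}, and the non-attainment of
nodal sets, as in \cite{MZ}. The link with $\kappa$ comes from
Lemma \ref{l:red}: taking the least superharmonic majorant preserves the
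Lipschitz constant and creates no mass outside $F$. That lemma shows in
passing that the supremum defining $\kappa(F)$ is attained by a positive
measure when $d\ge3$. Comparability with the positive version of $\kappa$
is due to Tolsa \cite{T1} and Volberg \cite{V}, and is not used for
(\ref{e:main1}), (\ref{e:main2}) or Theorem \ref{t:rem}.

The letters $c,c_0,c_1$ stand for positive constants depending only on
$d$, and $c$ may change from line to line. We write $f\asymp g$ when
$c^{-1}g\le f\le cg$, and $\HH^s$ is Hausdorff measure.

\section{Lipschitz potentials and a hitting estimate}

In this section we bound the cost of avoidance from below. To treat the
plane along with higher dimensions we allow a discount. From now on
$\alpha\in\{0,1\}$, and $\alpha=1$ if $d=2$. Put
$$
J^\alpha(A):=\E\int_{[0,\infty)}e^{-\alpha t}\,d|A|_t,\qquad
V^\alpha_F(x):=\inf\{J^\alpha(A):\ x+W+A\mbox{ avoids }F\},
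$$
so that $V^0_F=V_F$.

A continuous function $u$ is called $\alpha$-subharmonic in an open set
$U$ if $\Delta u\ge2\alpha u$ there in the sense of distributions.
Equivalently,
$$
u(y)\le\E\big[e^{-\alpha\tau}u(y+W_\tau)\big]
\qquad\mbox{whenever }\overline B(y,r)\subset U,
$$
where $\tau$ is the exit time of $W$ from $B(0,r)$. The terms
$\alpha$-superharmonic and $\alpha$-harmonic are defined accordingly.
Let $G_\alpha$ be the fundamental solution of $2\alpha-\Delta$ that
vanishes at infinity. Let $\UU^\alpha(F)$ be the family of $1$-Lipschitz
functions on $\R^d$ that vanish at infinity and are $\alpha$-subharmonic
in $F^c$.

\begin{lemma}\label{l:red}
Every $u\in\UU^\alpha(F)$ has a majorant $\wh u\in\UU^\alpha(F)$ that is
nonnegative, $\alpha$-superharmonic in $\R^d$ and $\alpha$-harmonic in
$F^c$.
\end{lemma}

\pf Let ${\cal S}$ be the family of continuous nonnegative
$\alpha$-superharmonic functions $w\ge u$ on $\R^d$, and let $\wh u$ be
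its pointwise infimum. Given $\eps>0$, the function
$\eps+\min(\|u\|_\infty,aG_\alpha)$ belongs to ${\cal S}$ when $a$ is
large. Thus ${\cal S}$ is nonempty and $\wh u$ vanishes at infinity.

If $w\in{\cal S}$ and $z\in\R^d$, then $w(\cdot+z)+|z|\in{\cal S}$,
because $u$ is $1$-Lipschitz. Hence $\wh u\le\wh u(\cdot+z)+|z|$, that is,
$\wh u$ is $1$-Lipschitz. The super-mean-value inequality passes to the
infimum, so $\wh u\in{\cal S}$.

Let $B$ be a ball with $\overline B\subset F^c$. Replace $\wh u$ in $B$
by the $\alpha$-harmonic function with the same boundary values. The new
function is nonnegative, $\alpha$-superharmonic and at most $\wh u$. It
still majorizes $u$, since $u$ is $\alpha$-subharmonic in $B$. So it
equals $\wh u$, and $\wh u$ is $\alpha$-harmonic in $B$. \qed

\begin{lemma}\label{l:rem}
If $F$ is removable, then every $u\in\UU^\alpha(F)$ is nonpositive. If
$F$ is not removable, there is $u\in\UU^\alpha(F)$ with $\wh u>0$
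everywhere.
\end{lemma}

\pf Suppose that $F$ is removable and $u\in\UU^\alpha(F)$. Take a ball
$B\supset F$ and $w\in C^1(\overline B)$ with $\Delta w=2\alpha\wh u$ in
$B$. Then $\wh u-w$ is Lipschitz in $B$ and harmonic in $B\setminus F$,
hence harmonic in $B$. So $\wh u$ is $\alpha$-harmonic in $\R^d$. As it
vanishes at infinity, $u\le\wh u=0$.

Suppose that $F$ is not removable. There is a Lipschitz function $w$ on
an open set $U\supset F$ such that $T:=\Delta w$ is nonzero and supported
in $F$. The distribution $u:=-G_\alpha*T$ is $\alpha$-harmonic in $F^c$,
and it tends to zero at infinity together with its gradient. In $U$ we
have $(\Delta-2\alpha)(u-w)=2\alpha w$, so $u-w\in C^1(U)$. Thus $u$ is a
nonzero Lipschitz function on $\R^d$. After multiplication by a suitable
real constant, it belongs to $\UU^\alpha(F)$ and takes a positive value.
The strong minimum principle gives $\wh u>0$. \qed

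The next estimate holds for all drifts, Markovian or not.

\begin{thm}\label{t:ver}
For every $u\in\UU^\alpha(F)$, every $x\notin F$ and every drift $A$,
$$
\wh u(x)\le J^\alpha(A)+\|\wh u\|_\infty\,\P(T_F<\infty).
$$
In particular, $u\le\wh u\le V^\alpha_F$ on $F^c$.
\end{thm}

\pf Write $h:=\wh u$, and assume $J^\alpha(A)<\infty$. For large $n$, let
$S_n:=\inf\{t\ge0:\dist(X_t,F)<1/n\}$. In $F^c$ the function $h$ is
smooth, with $\frac12\Delta h=\alpha h$ and $|\nabla h|\le1$. A jump of
$A$ changes $h(X)$ by at most its length. It\^o's formula therefore gives
$$
h(x)\le J^\alpha(A)
+\E\big[e^{-\alpha(t\wedge S_n)}h(X_{t\wedge S_n})\big].
$$
Almost surely $e^{-\alpha t}h(X_t)\to0$ as $t\to\infty$. This is clear if
$\alpha=1$. If $\alpha=0$, then $d\ge3$ and $|A|_\infty<\infty$, so
$|X_t|\to\infty$. Hence
$$
h(x)\le J^\alpha(A)+\|h\|_\infty\,\E[e^{-\alpha S_n};\,S_n<\infty].
$$
On $\{T_F=\infty\}$ the path keeps a positive distance from $F$ on each
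bounded time interval, so $S_n\to\infty$. If $\alpha=0$, then on this
event $S_n=\infty$ for large $n$, again because $|X_t|\to\infty$. Let
$n\to\infty$. \qed

\section{Two-sided estimates for the cost of avoidance}

In this section we show that the lower bound in Theorem \ref{t:ver} is
exact, and we deduce (\ref{e:main1}) and (\ref{e:main2}).

An \emph{impulse control} consists of stopping times
$T_1\le T_2\le\cdots$ of the filtration of $W$, tending to infinity, and
of vectors $\xi_i$ determined by $W$ up to time $T_i$. Between these
times the process moves like $W$. At a finite time $T_i$ it is displaced
from its current position $y_i$ to $y_i+\xi_i$; displacements occurring
at the same time are performed in order. The cost of the control is
$\E\sum_{T_i<\infty}e^{-\alpha T_i}|\xi_i|$. This is at least
$J^\alpha(A)$ for the drift $A_t=\sum_{T_i\le t}\xi_i$.

The control is \emph{safe} if there is a constant $\delta>0$ such that,
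almost surely, the path and all the points $y_i$, $y_i+\xi_i$ are at
distance at least $\delta$ from $F$. It is \emph{strongly safe} if the
same holds for the segments $[y_i,y_i+\xi_i]$. For $x\notin F$, let
$v(x)$ and $v^*(x)$ be the infima of the costs of safe and of strongly
safe controls started at $x$. Clearly $V^\alpha_F\le v\le v^*$.

Following \cite{KKR}, we call $F$ \emph{metrically removable} if it does
not affect the lengths of connecting curves. We use this in the following
form: every locally $1$-Lipschitz function on $F^c$ is $1$-Lipschitz.
Applying this to locally constant functions shows that $F^c$ is then
connected.

\begin{lemma}\label{l:dp}
The function $v$ extends to an element of $\UU^\alpha(F)$. If $F$ is
metrically removable, so does $v^*$.
\end{lemma}

\pf Choose $R$ with $F\subset B(0,R-1)$. For $|x|>R$, let $q(x)$ be the
expectation of $e^{-\alpha T}{\bf 1}_{\{T<\infty\}}$, where $T$ is the
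hitting time of $\overline B(0,R)$ by $x+W$. Then $q(x)\to0$ at infinity,
and $q$ has a constant value $q_0<1$ on $\{|x|=2R\}$. Consider the control
that displaces the process radially to $\{|x|=2R\}$ each time it reaches
$\{|x|=R\}$. It is strongly safe and costs $Rq(x)/(1-q_0)$. So $v$ and
$v^*$ are finite outside $\overline B(0,R)$ and vanish at infinity.

An initial displacement shows that $v(x)\le|x-y|+v(y)$ for $x,y\notin F$.
The same holds for $v^*$ when $[x,y]\subset F^c$. Thus $v$ is finite and
$1$-Lipschitz on $F^c$. If $F$ is metrically removable, then $v^*$ is
finite on the connected set $F^c$ and locally $1$-Lipschitz, hence
$1$-Lipschitz. In either case there is a $1$-Lipschitz extension to $\R^d$.

Let $\overline B(x,r)\subset F^c$, and let $z_1,\dots,z_m$ be an
$\eps$-net of $\partial B(x,r)$. For each $z_j$ choose a safe control
with cost at most $v(z_j)+\eps$. Starting from $x$, do nothing until the
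exit time $\tau$ from the ball, move to a nearest $z_j$, and then follow
the control chosen for $z_j$. This control is safe, as only finitely many
margins $\delta$ are involved. By the strong Markov property,
$$
v(x)\le\E\big[e^{-\alpha\tau}v(x+W_\tau)\big]+3\eps.
$$
So $v$ is $\alpha$-subharmonic in $F^c$. The move to $z_j$ is along a
chord of $\overline B(x,r)$, so the same argument applies to $v^*$. \qed

\begin{thm}\label{t:var}
For every $x\notin F$,
$$
V^\alpha_F(x)=v(x)=\wh v(x)=\max\{u(x):u\in\UU^\alpha(F)\}.
$$
If $F$ is metrically removable, these numbers also equal $v^*(x)$.
\end{thm}

\pf By Lemma \ref{l:dp} and Theorem \ref{t:ver},
$V^\alpha_F\le v\le\wh v\le V^\alpha_F$ on $F^c$, and every
$u\in\UU^\alpha(F)$ is at most $V^\alpha_F$ there. The same reasoning
applies to $v^*$. \qed

For the rest of this section, $d\ge3$ and $\alpha=0$.

\begin{thm}\label{t:cap}
There is a positive measure $\lambda_F$ on $F$ such that
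$\Gamma*\lambda_F$ is $1$-Lipschitz and equals $V_F$ on $F^c$. Moreover,
$$
\lim_{|x|\to\infty}\frac{V_F(x)}{\Gamma(x)}=\lambda_F(F)=\kappa(F).
$$
\end{thm}

\pf Let $\lambda_F:=-\Delta\wh v$. By Lemma \ref{l:red} this is a positive
measure on $F$, and $\wh v=\Gamma*\lambda_F$. Theorem \ref{t:var} gives
the first assertion and the first equality. Also
$\lambda_F(F)\le\kappa(F)$, by the definition of $\kappa$.

Conversely, let $u$ be as in the definition of $\kappa(F)$. By Liouville's
theorem, $u+\Gamma*\Delta u$ is constant, and we may take the constant to
be $0$. Then $u(x)/\Gamma(x)\to-\langle\Delta u,1\rangle$ at infinity.
Both $u$ and $-u$ belong to $\UU^0(F)$, so $|u|\le V_F$ on $F^c$. It
follows that $|\langle\Delta u,1\rangle|\le\lambda_F(F)$. \qed

For $x\in\R^d$ and $r>0$, let $\varphi_{x,r}(y):=\varphi((y-x)/r)$, where
$\varphi\in C_c^\infty(B(0,2))$ is fixed, $0\le\varphi\le1$, and
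$\varphi=1$ on $\overline B(0,1)$.

\begin{lemma}\label{l:loc}
Let $\lambda$ be a positive measure on $F$ such that $\Gamma*\lambda$ is
$1$-Lipschitz. Then $\Gamma*(\varphi_{x,r}\lambda)$ is $c$-Lipschitz, and
$$
\int\varphi_{x,r}\,d\lambda\le
c_0\min\big\{r^{d-1},\ \kappa(F\cap\overline B(x,2r))\big\}.
$$
\end{lemma}

\pf Put $u:=\Gamma*\lambda-\Gamma*\lambda(x)$ and
$f:=2\nabla\varphi_{x,r}\cdot\nabla u+u\Delta\varphi_{x,r}$. Then $f$ is
supported in $B(x,2r)$, $|f|\le c/r$, and
$\varphi_{x,r}\lambda=-\Delta(\varphi_{x,r}u)+f$. Hence
$\Gamma*(\varphi_{x,r}\lambda)=\varphi_{x,r}u+\Gamma*f$ is $c$-Lipschitz,
and $\int\varphi_{x,r}\,d\lambda=\int f\le cr^{d-1}$. The remaining bound
follows from the definition of $\kappa$. \qed

\begin{thm}\label{t:two}
There is $c=c(d)>1$ such that, for every compact $F\subset\R^d$ and every
$x\notin F$,
$$
c^{-1}\int_0^\infty\frac{\kappa(F\cap\overline B(x,r))}{r^{d-1}}\,dr
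\ \le\ V_F(x)\ \le\
c\int_0^\infty\frac{\kappa(F\cap\overline B(x,r))}{r^{d-1}}\,dr.
$$
\end{thm}

\pf By Theorem \ref{t:cap},
$V_F(x)=c\int_0^\infty\lambda_F(B(x,r))r^{1-d}\,dr$. The upper bound thus
follows from Lemma \ref{l:loc}.

For the lower bound, put $F_j:=F\cap\overline B(x,2^j)$ and
$k_j:=\kappa(F_j)$ for $j\in{\bf Z}$. The integral is comparable to the
finite sum $S:=\sum_j2^{j(2-d)}k_j$, which we may assume positive. Fix
$N=N(d)$ with $c_02^{N(2-d)}\le1/2$, and define
$$
\nu_j:=(1-\varphi_{x,2^{j-N-1}})\,\lambda_{F_j},\qquad
a_j:=2^{j(2-d)}\nu_j(\R^d),\qquad S':=\sum_ja_j,
$$
where $\lambda_\emptyset:=0$. Only finitely many $\nu_j$ are nonzero, and
$\nu_j$ is carried by $F\cap\{2^{j-N-1}\le|y-x|\le2^j\}$. By
Lemma \ref{l:loc}, $\Gamma*\nu_j$ is $c$-Lipschitz, $a_j\le c2^j$, and
$\nu_j(\R^d)\ge k_j-c_0k_{j-N}$. The last inequality gives
$$
S'\ge(1-c_02^{N(2-d)})S\ge S/2.
$$
Since $a_j\le c2^j$, we can choose $c_1$ so small that the indices with
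$2^j<c_1S'$ contribute at most $S'/2$ to $S'$. Let
$$
u:=\sum_{j:\,2^j\ge c_1S'}\Gamma*\nu_j.
$$
Then $u$ is harmonic in $F^c$, vanishes at infinity, and $u(x)\ge cS'$.

It remains to bound $|\nabla u(y)|$. Put $r:=|y-x|$. A term with
$2^{j+1}\le r$ contributes at most $c(2^j/r)^{d-1}$. A term with
$2^{j-N-2}\ge r$ contributes at most $ca_j2^{-j}\le ca_j/(c_1S')$. Each of
these two groups has sum at most $c$. There are at most $N+3$ other terms,
and each is $c$-Lipschitz. So a constant multiple of $u$ belongs to
$\UU^0(F)$, and Theorem \ref{t:ver} gives $V_F(x)\ge cS$. \qed

\begin{corollary}\label{c:hit}
For every $x\notin F$ and every drift $A$,
$$
\E|A|_\infty+c\,{\rm diam}(F)\,\P(T_F<\infty)\ \ge\ V_F(x).
$$
\end{corollary}

\pf Lemma \ref{l:loc} gives $\lambda_F(B(y,r))\le cr^{d-1}$ for all balls,
and $\lambda_F(F)\le c\,{\rm diam}(F)^{d-1}$. Therefore
$\|\Gamma*\lambda_F\|_\infty\le c\,{\rm diam}(F)$. Apply
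Theorem \ref{t:ver} with $u=v$. \qed

\section{A Brownian characterization of removable sets}

In this section $d\ge2$. We show that for removable sets a small expected
cost can be upgraded to a small cost on every path, over an infinite time
horizon and without discount.

\begin{thm}\label{t:rem}
For a compact set $F\subset\R^d$, the following are equivalent.
\begin{description}
\item{(1)} $F$ is removable for Lipschitz harmonic functions.
\item{(2)} For every $x\notin F$ and $\eps>0$ there is a drift $A$ with
$|A|_\infty\le\eps$ almost surely such that $x+W+A$ avoids $F$.
\item{(3)} For some $x\notin F$ there are drifts $A^n$ such that
$\E|A^n|_\infty\to0$ and the probability that $x+W+A^n$ hits $F$ tends
to $0$.
\end{description}
\end{thm}

\pf Take $\alpha=1$. Obviously (2) implies (3). By Theorem \ref{t:ver} and
Lemma \ref{l:rem}, (3) implies (1).

Assume (1). Then $v=0$ on $F^c$, by Theorem \ref{t:var} and
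Lemma \ref{l:rem}. Fix a countable dense set $Z\subset F^c$, and put
$\eps_k:=\eps2^{-k-1}$ for $k\ge1$. By Markov's inequality, for each
$z\in Z$ and each $k$ there is a safe control from $z$ whose displacements
during $[0,1]$ have total length at most $\eps_k$ with probability at
least $1/2$.

We build $A$ in stages. Stage $k$ begins at a point of $F^c$. Jump to the
first point $z$, in a fixed enumeration of $Z$, that lies within distance
$\eps_k$. Then follow the control chosen for $z$ and $k$. The stage ends
after one unit of time, or earlier if the next displacement would bring
the total length used by this control above $\eps_k$. In the second case
that displacement is omitted. Either way the stage ends at a point of
$F^c$, and it has used total length at most $2\eps_k$.

Given the past, each stage lasts a full unit of time with probability at
least $1/2$. So almost surely infinitely many stages do, and $A$ is
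defined for all time. The process avoids $F$, and
$|A|_\infty\le\sum_k2\eps_k=\eps$. \qed

\section{Avoidance by diffusions with smooth drifts}

In this section we replace impulse controls by ordinary diffusions. For
metrically removable sets this entails no loss at all.

\begin{thm}\label{t:smooth}
Let $F$ be metrically removable, $x\notin F$ and $\eps>0$. There are an
open set $\Omega\ni x$ with $\dist(\Omega,F)>0$ and a smooth vector field
$b$ on $\Omega$ with the following properties. The solution of
$$
dY_t=dW_t+b(Y_t)\,dt,\qquad Y_0=x,
$$
exists and stays in $\Omega$ for all time, and
$$
\E\int_0^\infty e^{-\alpha t}|b(Y_t)|\,dt\le V^\alpha_F(x)+\eps.
$$
\end{thm}

\pf By Theorem \ref{t:var} there is a strongly safe control from $x$, with
some margin $\delta$, whose cost is at most $V^\alpha_F(x)+\eps/2$. Let $X$
be the controlled process. Define a positive measure $\rho$ and a vector
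measure $\mu$ by
$$
\int f\,d\rho:=\E\int_0^\infty e^{-\alpha t}f(X_t)\,dt,\qquad
\int g\cdot d\mu:=\E\sum_{T_i<\infty}e^{-\alpha T_i}
\int_0^1g(y_i+s\xi_i)\cdot\xi_i\,ds.
$$
Both vanish on $\{\dist(\cdot,F)<\delta\}$, and
$|\mu|(\R^d)\le V^\alpha_F(x)+\eps/2$. The measure $\rho$ is locally
finite. This is clear for $\alpha=1$. For $\alpha=0$ it follows from
It\^o's formula applied to the bounded Lipschitz function $\Gamma*f$,
where $0\le f\in C_c^\infty$. Now apply It\^o's formula to
$e^{-\alpha t}f(X_t)$ with $f\in C_c^\infty$, and let $t\to\infty$. We
obtain
$$
\alpha\rho-\tfrac12\Delta\rho+\dv\mu=\delta_x.
$$

Let $\psi$ be a smooth probability density supported in $B(0,\delta/8)$,
and put $\psi_x:=\psi(\cdot-x)$. Let
$\Omega_0:=\{\dist(\cdot,F)>\delta/4\}$, and choose a Schwartz function
$\chi\ge0$ with $\{\chi>0\}=\Omega_0$. For $\eta>0$ set
$$
\rho_1:=\rho*\psi+\eta\chi^2,\qquad
\mu_1:=\mu*\psi+\eta\chi\nabla\chi,\qquad
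b_1:=\mu_1/\rho_1\quad\mbox{on }\Omega_0.
$$
We fix $\eta$ so small that $\int|\mu_1|\le V^\alpha_F(x)+\eps$. The field
$b_1$ is smooth. Since $\frac12\Delta\chi^2=\dv(\chi\nabla\chi)$,
\begin{equation}\label{e:fp}
\alpha\rho_1-\tfrac12\Delta\rho_1+\dv\mu_1\ge\psi_x.
\end{equation}

Let $Y$ be the diffusion in $\Omega_0$ with generator
$L:=\frac12\Delta+b_1\cdot\nabla$, initial density $\psi_x$ and lifetime
$\zeta$. We claim that, for all Borel $f\ge0$,
\begin{equation}\label{e:occ}
\E\int_0^\zeta e^{-\alpha t}f(Y_t)\,dt\le\int f\rho_1.
\end{equation}
Let $U$ be a bounded smooth open set with $\overline U\subset\Omega_0$,
and let $0\le f\in C_c^\infty(U)$. Let $w\ge0$ solve $(\alpha-L)w=f$ in
$U$, with $w=0$ on $\partial U$. The outer normal derivative of $w$ is
nonpositive. Green's formula and (\ref{e:fp}) give
$$
\int_Uf\rho_1
=\int_Uw\big(\alpha\rho_1-\tfrac12\Delta\rho_1+\dv\mu_1\big)
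-\tfrac12\int_{\partial U}\rho_1\,\partial_nw
\ \ge\ \int_Uw\,\psi_x.
$$
The last integral is the left side of (\ref{e:occ}) with $\zeta$ replaced
by the exit time from $U$. Letting $U$ increase to $\Omega_0$ proves
(\ref{e:occ}) for smooth compactly supported $f\ge0$, and hence for all
Borel $f\ge0$. In particular,
\begin{equation}\label{e:cost}
\E\int_0^\zeta e^{-\alpha t}|b_1(Y_t)|\,dt\le V^\alpha_F(x)+\eps.
\end{equation}

Next we show that $\zeta=\infty$ almost surely. By (\ref{e:cost}), on
$\{\zeta<\infty\}$ the limit $Y_{\zeta-}$ exists, and it must lie on
$\partial\Omega_0$. So $\log\chi(Y_t)\to-\infty$ as $t\uparrow\zeta$, and
near time $\zeta$ the path stays in
$O:=\Omega_0\cap\{\dist(\cdot,F)<\delta/2\}$. On $O$ we have
$\rho_1=\eta\chi^2$ and $b_1=\nabla\log\chi$, whence
$$
L\log\chi=\frac{\Delta\chi}{2\chi}+\frac12|\nabla\log\chi|^2.
$$
By (\ref{e:occ}),
$$
\E\int_0^\zeta e^{-\alpha t}{\bf 1}_O(Y_t)
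\Big(|\nabla\log\chi|^2+\frac{|\Delta\chi|}{\chi}\Big)(Y_t)\,dt
\le\eta\int\big(|\nabla\chi|^2+\chi|\Delta\chi|\big)<\infty.
$$
Thus, on $\{\zeta<\infty\}$, both the martingale term and the finite
variation term in It\^o's formula for $\log\chi(Y_t)$ converge as
$t\uparrow\zeta$. This is a contradiction unless $\P(\zeta<\infty)=0$.

We have proved non-explosion and (\ref{e:cost}) for the initial density
$\psi_x$. Both therefore hold for some starting point
$y\in B(x,\delta/8)$. Take $\Omega:=\Omega_0+x-y$ and
$b:=b_1(\cdot+y-x)$. Then $\dist(\Omega,F)\ge\delta/8$, and the proof is
complete. \qed

We call a compact set \emph{negligible} if it is both removable and
metrically removable. A removable set has Lebesgue measure zero, since
the Newtonian or logarithmic potential of its indicator is of class $C^1$.
To recognize negligible sets we quote three known results.
\begin{description}
\item{(A)} A compact planar set is removable if and only if it has zero
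analytic capacity, that is, if and only if it is removable for bounded
holomorphic functions \cite{T1}.
\item{(B)} If $\HH^{d-1}(F)<\infty$, then $F$ is removable if and only if
it is purely unrectifiable, that is, it meets every Lipschitz
hypersurface in an $\HH^{d-1}$-null set \cite{DM,NTV}.
\item{(C)} If $\HH^{d-1}(F)<\infty$ and $F$ is purely unrectifiable, then
its projection on almost every hyperplane is $\HH^{d-1}$-null. This is
the Besicovitch--Federer theorem \cite[Chapter 18]{M}.
\end{description}
See \cite{KKR} for results related to the next lemma. We include its
short proof.

\begin{lemma}\label{l:neg}
If $F$ is removable, and either $d=2$ or $\HH^{d-1}(F)<\infty$, then $F$ is
negligible. In particular, compact $\HH^{d-1}$-null sets are negligible.
\end{lemma}

\pf Let $u$ be locally $1$-Lipschitz on $F^c$. If $\HH^{d-1}(F)<\infty$,
then by (B) and (C) the lines that miss $F$ are dense among all lines.
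The function $u$ is $1$-Lipschitz on each of them, and hence on $F^c$.

Suppose that $d=2$. By truncation we may assume that $u$ is bounded. Let
$g:=\overline\partial u$ on $F^c$, so that $|g|\le1/2$. Let $D\supset F$ be
a disc, and let $w$ be the Cauchy transform of $g{\bf 1}_D$, which is
bounded and satisfies $\overline\partial w=g$ in $D$. Then $u-w$ is
bounded and holomorphic in $D\setminus F$. By (A) it extends
holomorphically to $D$. As $F$ has zero area, $\overline\partial u=g$ in
the sense of distributions on $D$. Since $u$ is real, its distributional
gradient has length $2|g|\le1$. So $u$ is $1$-Lipschitz on $D\setminus F$,
and $D$ is arbitrary. \qed

\begin{remark}{\rm
Symmetric diffusions in equilibrium cannot achieve these costs. The
diffusion with drift $\frac12\nabla\log m$ is symmetric with respect to
$m\,dx$, and in equilibrium it spends $\frac12\int|\nabla m|$ per unit
time. Suppose that $m$ is smooth, vanishes near $F$, and equals $1$
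outside a compact set. By the classical boxing inequality,
$\int|\nabla m|$ is at least a constant times the $(d-1)$-dimensional
Hausdorff content of $F$. This content is positive for the four-corner
Cantor set, although that set has zero analytic capacity \cite{G}.}
\end{remark}

\section{Simultaneous avoidance and self-avoiding paths}

In this section we avoid countably many negligible sets at once, and we
allow the sets to depend on the past of the path. All drifts will be
absolutely continuous.

Fix $x\in\R^d$. A \emph{constraint} consists of numbers $0\le r<s<t$ and a
map $K$ from $C([0,r];\R^d)$ to the nonempty compact subsets of $\R^d$,
subject to two conditions. First, $K$ is $1$-Lipschitz from the uniform
norm to the Hausdorff distance. Second, $K(x+W)$ is almost surely
negligible. Here $K$ is applied to the restriction of a path to $[0,r]$.
A path $\omega$ \emph{obeys} the constraint if
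$\omega([s,t])\cap K(\omega)=\emptyset$.

\begin{lemma}\label{l:step}
Let $(r,s,t,K)$ be a constraint, and let $\eps,\eta>0$. Suppose that $Z$
is an $(\FF_t)$-Brownian motion started at $x$ under a probability $\Q$.
There is a bounded progressively measurable process $\beta$, vanishing
outside $[s,t]$ and with $\int_s^t|\beta_u|\,du\le\eps$, such that
$Z+\int_0^\cdot\beta_u\,du$ obeys the constraint with $\Q$-probability at
least $1-\eta$.
\end{lemma}

\pf Let $b$ be a bounded Lipschitz vector field on $\R^d$. For a compact
set $F$ and a point $y$, let $Y$ solve $dY_u=dW_u+b(Y_u)\,du$ with
$Y_0=y$, and put
$$
p_b(F,y):=\P\Big(Y([0,t-s])\cap F=\emptyset,\
\int_0^{t-s}|b(Y_u)|\,du<\eps\Big).
$$
The path of $Y$ depends continuously on $y$. By Fatou's lemma, the set
$O_b:=\{p_b>1-\eta/2\}$ is therefore open in the separable metric space of
pairs $(F,y)$.

If $F$ is negligible and $y\notin F$, then $V^1_F(y)=0$ by
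Theorem \ref{t:var} and Lemma \ref{l:rem}. Apply Theorem \ref{t:smooth}
and Markov's inequality, and cut off the vector field outside a large
compact subset of $\Omega$. This shows that $(F,y)\in O_b$ for some $b$.
By Lindel\"of's theorem, countably many of the sets $O_b$ cover all such
pairs.

The set $K(Z)$ is $\Q$-almost surely negligible, and so it has Lebesgue
measure zero. As $r<s$, we have $Z_s\notin K(Z)$ almost surely. Hence
there are $b_1,\dots,b_m$ such that
$(K(Z),Z_s)\in O_{b_1}\cup\dots\cup O_{b_m}$ with $\Q$-probability at
least $1-\eta/2$. On this event, which belongs to $\FF_s$, take the first
suitable $b_j$. Solve $dY_u=dZ_u+b_j(Y_u)\,du$ on $[s,t]$ with $Y_s=Z_s$.
Let $\beta_u:=b_j(Y_u)$ until the integral of $|\beta|$ reaches $\eps$,
and let $\beta:=0$ in all other cases. The Markov property of $Z$ at time
$s$ gives the assertion. \qed

\begin{thm}\label{t:sim}
Given countably many constraints and $\eps>0$, there is a progressively
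measurable process $\beta$ with $\int_0^\infty|\beta_u|\,du\le\eps$ such
that
$$
X_t=x+W_t+\int_0^t\beta_u\,du
$$
almost surely obeys all of them.
\end{thm}

\pf List the constraints in a sequence $(r_k,s_k,t_k,K_k)$ in which each
appears infinitely often. It is then enough that $X$ almost surely obey
all but finitely many terms of the sequence.

Put $X^0:=x+W$ and $\eps_1:=\eps/2$. Suppose that $X^{k-1}$ has been
constructed, and that its drift has a bounded density vanishing after a
fixed time. By Girsanov's theorem, $X^{k-1}$ is a Brownian motion under a
probability $\Q$ equivalent to $\P$. Apply Lemma \ref{l:step} to the $k$th
constraint, with budget $\eps_k$ and with $\eta$ sufficiently small. We
obtain a bounded process $\beta^k$ such that
$X^k:=X^{k-1}+\int_0^\cdot\beta^k_u\,du$ violates this constraint with
$\P$-probability less than $2^{-k}$. Disjoint compact sets are at positive
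distance, so there is $\delta_k>0$ with
\begin{equation}\label{e:margin}
\P\Big(\dist\big(X^k([s_k,t_k]),K_k(X^k)\big)\le\delta_k\Big)\le2^{-k}.
\end{equation}
Set $\eps_{k+1}:=\min(\eps_k/2,\delta_k/8)$ and continue.

Let $\beta:=\sum_k\beta^k$. The series converges in $L^1(0,\infty)$ on
every path, and
$$
\int_0^\infty|\beta_u|\,du\le\eps,\qquad
\sup_t|X_t-X^k_t|\le\sum_{j>k}\eps_j\le\delta_k/4.
$$
Outside the event in (\ref{e:margin}), the distance between
$X([s_k,t_k])$ and $K_k(X)$ is therefore at least $\delta_k/2$. The
Borel--Cantelli lemma finishes the proof. \qed

Take constant maps $K$ and intervals $[s,t]=[1/n,n+1]$. We see that any
countable union of negligible compact sets, even a dense one, can be
avoided at all positive times with total variation at most $\eps$.
Together with Theorem \ref{t:rem}, Lemma \ref{l:neg}, (A) and (B), this
gives the following characterizations.

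\begin{corollary}\label{c:geo}
Let $F\subset\R^d$ be compact and let $x\notin F$. Consider the following
property: for every $\eps>0$ there is a progressively measurable process
$\beta$ with $\int_0^\infty|\beta_u|\,du\le\eps$ such that
$x+W+\int_0^\cdot\beta_u\,du$ almost surely never hits $F$.
\begin{description}
\item{(1)} If $d=2$, this property holds if and only if $F$ has zero
analytic capacity.
\item{(2)} If $d\ge2$ and $\HH^{d-1}(F)<\infty$, it holds if and only if
$F$ is purely unrectifiable.
\end{description}
\end{corollary}

Three-dimensional Brownian motion has double points in every time interval
\cite{DEK}. By Girsanov's theorem, they persist under any drift with
$\int_0^\infty|\beta_u|^2\,du<\infty$ almost surely. With the exponent $1$
in place of $2$, they can all be removed.

\begin{thm}\label{t:simple}
Let $d=3$. For every $\eps>0$ there is a progressively measurable process
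$\beta$ with $\int_0^\infty|\beta_u|\,du\le\eps$ such that, almost surely,
the path
$$
t\mapsto W_t+\int_0^t\beta_u\,du
$$
is one-to-one on $[0,\infty)$.
\end{thm}

\pf For rational numbers $0<r<s<t$, let $K(\omega):=\omega([0,r])$. The
Brownian range in $\R^3$ is almost surely $\HH^2$-null, since its exact
Hausdorff gauge is $\ell^2\log\log(1/\ell)$ \cite{CT}. By
Lemma \ref{l:neg}, $(r,s,t,K)$ is a constraint. Apply Theorem \ref{t:sim}
to all these constraints. If the resulting path took the same value at
times $a<a'$, it would violate every constraint with $a<r<s<a'<t$. \qed

\end{document}
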